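\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\EE}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\dB}{\,d\mathbf B}
\newcommand{\hh}{\mathfrak h}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Strong stability for general long-range interactions]
{Strong stability and propagation of chaos for the Boltzmann equation with general long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spatially homogeneous Boltzmann equation without angular cutoff is globally well posed in $L^1$, for large data of finite weighted entropy and for collision kernels with no product structure. The main points are the following.

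\noindent$\bullet$ The solution is unique and depends Lipschitz continuously on the datum in the norm of $L^1((1+|v|^2)dv)$. No derivative of the datum is needed. This estimate is new even for hard potentials.

\noindent$\bullet$ Regularity of the kernel is assumed only for grazing collisions. The results apply to the exact kernels of the Lennard-Jones, Morse and Yukawa potentials, and of any potential with a regular tail $O(|x|^{-4})$ and an arbitrary core.

\noindent$\bullet$ For all these interactions, Kac's particle system converges to the solution when the number of particles grows and the cutoff is removed, at any relative speed.

\noindent$\bullet$ The proof splits a grazing collision into a spherical and a radial displacement. This lets us control the difference of two solutions by the entropy dissipation alone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

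This paper extends the $L^1$ theory of the spatially homogeneous Boltzmann equation
\begin{equation}\label{B}
\partial_tf=Q(f,f),\qquad t\ge0,\quad v\in\R^3,
\end{equation}
to the long-range potentials used for real gases. A collision changes the velocities $v,v_*$ into
\[
v'=\frac{v+v_*}2+\frac r2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac r2\sigma,\qquad r=|v-v_*|,\quad\sigma\in\Sp.
\]
Let $\theta$ be the angle between $\sigma$ and $v-v_*$. A bar will denote the average over the azimuth of $\sigma$ at fixed $\theta$. The collision kernel is a nonnegative measure $B(r,d\theta)$ on $[0,\pi]$, Borel in $r$, with $B(0,\cdot)=0$. We write $f_*=f(v_*)$, $f'=f(v')$, $f_*'=f(v_*')$ and
\[
\int(\cdots)\dB=\iint_{\R^6}\int_0^\pi\overline{(\cdots)}\,B(r,d\theta)\,dv\,dv_*,
\qquad \jb{Q(g,f),\varphi}=\int g_*f(\varphi'-\varphi)\dB .
\]
The measure $\mathbf B$ is invariant under the exchange of the two particles and under the exchange of $(v,v_*)$ with $(v',v_*')$. We assume that $B=B^0+B^1$ with the following properties.

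\smallskip
{\bf (A1).} The part $B^0$ is nonnegative and $B^0(r,[0,\pi])\le C(1+r^2)$.

\smallskip
{\bf (A2).} There is a $\sigma$-finite measure space $(\cI,\mu)$ such that $B^1=\int_\cI B_p\,d\mu(p)$, where $B_p(r,\cdot)$ is a mass $\Phi_p(r)$ at the angle $\Theta_p(r)$. The functions $\Phi,\Theta$ are jointly measurable and locally Lipschitz in $r>0$. There are measurable numbers $R_p\ge1$ and $0<\vartheta_p\le\kappa_p\le1/R_p$ such that
\begin{gather*}
0\le\Phi_p\le1,\qquad r|\partial_r\Phi_p|\le C,\qquad
\Phi_p(r)=0\ \text{ unless }\ R_p/4\le\max(1,r)\le R_p,\\
0\le\Theta_p\le\vartheta_p,\qquad r|\partial_r\Theta_p|\le\kappa_p,\qquad\int_\cI\kappa_p^2\,d\mu<\infty .
\end{gather*}

{\bf (A3).} Set $W(\xi)=1+\int_\cI\min(R_p^{-2},\vartheta_p^2\xi^2)\,d\mu$. For every $r_0>0$ there is $c>0$ such that
\[
1+\int\min(1,\theta^2\xi^2)B^1(r,d\theta)\ge c(1+r)^{-4}W(\xi)\qquad\text{for }r\ge r_0,\ \xi\ge0 .
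\]

\begin{rmk}
One should think of $p$ as a dyadic range of speeds together with an impact parameter. Assumption (A3) says that the angular singularity has the same strength at all speeds. It need not be a power, and it may be absent. Concrete kernels are given in Theorem \ref{T3}.
\end{rmk}

Let $\hh(x,y)=x\log(x/y)-x+y$, so that $\hh(x,y)\ge(\sqrt x-\sqrt y)^2$. The entropy dissipation is
\[
D(f)=\frac12\int\hh(ff_*,f'f_*')\dB .
\]
We work with the energy-conserving version of Villani's H-solutions \cite{V}.

\begin{defi}
An H-solution on $[0,T]$ is a weakly continuous family of probability densities $f_t$ such that $\int f_t|v|^2dv$ is finite and constant,
\[
\sup_{t\le T}\int f_t\log_+f_t\,dv+\int_0^TD(f_t)\,dt<\infty,
\]
and $\int f_t\varphi=\int f_0\varphi+\int_0^t\jb{Q(f,f),\varphi}\,ds$ for all $\varphi\in C_c^2(\R^3)$ and $t\le T$.
\end{defi}

\subsection{Motivation and review of earlier results}
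With angular cutoff, equation \eqref{B} is stable in weighted $L^1$ spaces, and no smoothness of the data is involved; see Arkeryd \cite{A} and Mischler--Wennberg \cite{MW}. A classical potential of infinite range never has an integrable kernel. For such kernels there are two approaches to uniqueness.

The first uses weak distances. It goes back to Tanaka \cite{Ta} and Toscani--Villani \cite{TV} for Maxwell molecules. It was extended to kernels of the type $r^\gamma\theta^{-1-2s}d\theta$ by Fournier--Mouhot \cite{FM}, Fournier--Gu\'erin \cite{FG} and Heydecker \cite{Hey}. In particular, \cite{Hey} proves uniqueness and Wasserstein stability for measures with enough moments when $0\le\gamma\le1$ and $s<1/2$. These proofs couple collisions at nearby relative speeds, so they use the regularity in $r$ of the whole kernel.

The second uses strong norms and smooth solutions. For product kernels, Desvillettes and Mouhot \cite{DM} proved a weighted $L^1$ stability estimate. Its constant depends on $W^{1,1}$ norms of the solutions if $s<1/2$, and on $W^{2,1}$ norms if $s\ge1/2$. They could propagate the required norm only in the first case. Well-posedness in Sobolev spaces, including strong singularities, was obtained by He \cite{He12}, and recently in critical spaces for very soft potentials by Dong--Guo--Ji \cite{DGJ}.

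Kac's problem \cite{K} of deriving \eqref{B} from a particle system has been solved without cutoff for Maxwell molecules \cite{MM}, hard potentials \cite{Hey} and soft potentials \cite{FMi,Tab,Du}. All these works concern product kernels.

Two questions remain.
\begin{enumerate}
\item The product form reflects the homogeneity of an inverse power potential. The Lennard-Jones kernel does not have it. Its density is unbounded at a rainbow angle that moves with $r$, and at low speeds the deflection function diverges at an orbiting impact parameter \cite{FW}. Do uniqueness for large data and propagation of chaos hold for such kernels?
\item Does the Lipschitz stability in $L^1$ of the cutoff theory survive without cutoff, for data with no smoothness?
\end{enumerate}
To our knowledge both were open. We answer them affirmatively.

\subsection{Notation and main results}
We set $\jb v=(1+|v|^2)^{1/2}$, $w=\jb v^2$, $\|f\|_{L^q_k}=\|\jb v^kf\|_{L^q}$ and $\{\varphi\}=\varphi'+\varphi_*'-\varphi-\varphi_*$. The symbols $\lesssim$ and $\sim$ denote one-sided and two-sided bounds up to constants. The operators with kernels $B^0,B^1$ are $Q^0,Q^1$. The size of a datum is measured by
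\[
\cM(f_0)=\int f_0\log(e+f_0)\jb v^{18}\,dv .
\]

Our first result is well-posedness in the strong norm.

\begin{thm}\label{T1}
Assume (A1)--(A3). For every probability density $f_0$ with $\cM(f_0)<\infty$ and every $T>0$, there is exactly one H-solution on $[0,T]$ with datum $f_0$. Two such solutions satisfy
\begin{equation}\label{stab}
\sup_{t\le T}\|f_t-g_t\|_{L^1_2}\le C\|f_0-g_0\|_{L^1_2},
\end{equation}
where $C$ depends only on $B$, $T$ and an upper bound for $\cM(f_0)+\cM(g_0)$.
\end{thm}

\begin{rmk}
There is no smallness condition, and the data may be unbounded and have vacuum. The weighted bounds are assumed at time zero only. We have not optimized the exponent $18$.
\end{rmk}

Next we consider the particle system. Let
\[
\cI_n=\{\kappa_p\ge1/n\},\qquad B^1_n=\int_{\cI_n}B_p\,d\mu,\qquad B_n=1_{r\le n}B^0+B^1_n .
\]
The kernels $B_n$ have bounded mass and increase to $B$. Kac's process is the jump process on $\R^{3N}$ in which each pair $i<j$ collides according to the kernel $B_n/N$. Its empirical measure is $\pi^N_t=N^{-1}\sum_i\delta_{V_i(t)}$.

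\begin{thm}\label{T2}
Under the assumptions of Theorem \ref{T1}, let the $V_i(0)$ be independent with density $f_0$, and let $n=n(N)$ be any sequence tending to infinity. Then $\pi^N_t$ converges weakly to $f_t$ as $N\to\infty$, in probability and uniformly for $t\le T$.
\end{thm}

Finally we describe the interactions that are covered. The kernel of a radial potential $U$ is the image of $2\pi r\,b\,db$ under the deflection angle $b\mapsto\theta(r,b)\in[0,\pi]$, where $b$ is the impact parameter.

\begin{thm}\label{T3}
Assumptions (A1)--(A3) hold in the following cases.
\begin{enumerate}
\item $B$ is the kernel of a potential $U$ which is $C^2$ on some interval $[\rho_0,\infty)$, tends to zero at infinity, and satisfies, for $\rho\ge\rho_1\ge\rho_0$,
\begin{equation}\label{U}
0<\rho^5|\dot U(\rho)|\lesssim\rho_1^5|\dot U(\rho_1)|,\qquad
|\ddot U(\rho)|\lesssim\rho^{-6},\qquad|U\ddot U|\lesssim\dot U^2 .
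\end{equation}
For trajectories that reach $\{\rho\le\rho_0\}$, the angle $\theta(r,b)$ may be any Borel function.
\item $B=r^\gamma\mathsf b(\theta)d\theta$, where $\mathsf b\sim\theta^{-1-2s}$ near zero and $\mathsf b$ is integrable away from zero, with $s>0$, $\gamma\ge0$ and $\gamma+2s<2$.
\end{enumerate}
\end{thm}

\begin{rmk}
Condition \eqref{U} holds for the Lennard-Jones, Buckingham, Sutherland, Morse and Yukawa potentials. It also holds for the ion--atom potential $\rho^{-12}-\rho^{-4}$ and for $\rho^{-k}$ with $k\ge4$. For these last potentials uniqueness was known in a larger class of data \cite{Hey}, and the new statement is \eqref{stab}.
\end{rmk}

\subsection{The strategy: geometric decomposition and a relative threshold}
Let $h=f-g$ and $m=f+g$. The difficult terms in the evolution of $\|h\|_{L^1}$ have the form $\jb{Q(h,f),\psi}$ with $\psi=\operatorname{sign}h$. If $\psi$ is only known to be bounded, all derivatives fall on $f$. The entropy dissipation controls only half of them.

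\subsubsection{Sharing the derivatives}
For fixed $v_*$, write $v=v_*+r\tau$ with $\tau\in\Sp$. Then $v'=v_*+r\cos(\theta/2)\varsigma$, where $\varsigma\in\Sp$ makes the angle $\theta/2$ with $\tau$. Following He \cite{He}, we insert the point $\tilde v=v_*+r\varsigma$:
\begin{equation}\label{geo}
\psi(v')-\psi(v)=\big(\psi(\tilde v)-\psi(v)\big)+\big(\psi(v')-\psi(\tilde v)\big).
\end{equation}
The first jump is symmetric on each sphere centered at $v_*$, whatever the kernel is. The second has length $O(r\theta^2)$. With a frequency splitting, this distributes the derivatives evenly between $\sqrt f$ and $\psi$, and only the $L^1_2$ norm of $h$ appears.

\subsubsection{Regularizing the sign}
We replace $\operatorname{sign}h$ by $h/(\delta m)$, truncated to $[-1,1]$. The equation then dissipates $\delta$ times the energy of $\psi$. Absorbing the difficult terms costs $\|h\|_{L^1_2}^2/\delta$ times an integrable function of time. We do not let $\delta$ tend to zero. Instead we take it proportional to $\sup_t\|h\|_{L^1_2}$, and the estimate becomes linear.

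\subsection{Organization of the paper}
Section \ref{S2} contains the functional estimates for $Q^1$. In Section \ref{S3} we derive weighted bounds for every H-solution. Section \ref{S4} proves \eqref{stab}. Section \ref{S5} treats Kac's process, which also gives existence. Section \ref{S6} contains a lemma on Legendre polynomials and the proof of Theorem \ref{T3}.

\section{Upper and lower bounds for the grazing part of the operator}\label{S2}

Put $\ell_p=R_p\vartheta_p\le1$. A collision of type $p$ satisfies $|v'-v|\le\ell_p$. Moreover $|v'-v|=r\sin(\theta/2)$ and $\overline{v'-v}=-\sin^2(\theta/2)(v-v_*)$. Taylor's formula therefore gives
\begin{equation}\label{taylor}
\Phi_p\,|\overline{\varphi'-\varphi}|\lesssim\vartheta_p^2\jb{v_*}^2
\Big(\jb v|\nabla\varphi(v)|+\jb v^2\sup_{|y|\le1}|\nabla^2\varphi(v+y)|\Big).
\end{equation}
In particular the weak formulation makes sense. We define
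\begin{gather*}
\cA_{p,v_*}(u,\varphi)=\int\Phi_p\,u\,\overline{(\varphi'-\varphi)}\,dv,\qquad
\cE_{p,v_*}(u)=\int\Phi_p\,\overline{(u'-u)^2}\,dv,\\
\cE_k(g;u)=\int g_*\jb v^{2k}(u'-u)^2\dB^1 .
\end{gather*}
For nonsmooth $\varphi$, the expression $\jb{Q^1(g,f),\varphi}$ means $\iint g_*\cA_{p,v_*}(f,\varphi)\,d\mu\,dv_*$, whenever this converges absolutely.

Let $\nu$ be the mixture, with weight $R_p^{-2}d\mu(p)$, of the uniform probability measures on the balls $\{|y|\le\ell_p\}$. Then $\int|y|^2d\nu<\infty$. With $\triangle_yu=u(\cdot+y)-u$, set
\begin{gather*}
\|u\|_{X_k}^2=\int\jb v^{2k}\Big(u^2+\int(\triangle_yu)^2d\nu(y)\Big)dv,\qquad
\cN_k(f,\varphi)^2=\iint\jb v^{2k}f(\triangle_y\varphi)^2d\nu\,dv,\\
N_p(u)^2=\int\big(\kappa_p^2+\min(1,\ell_p^2|\xi|^2)\big)|\hat u(\xi)|^2d\xi .
\end{gather*}
By Plancherel's theorem,
\begin{equation}\label{sumN}
\int_\cI R_p^{-2}N_p(u)^2d\mu\lesssim\|u\|_{X_0}^2 .
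\end{equation}

We also decompose the velocity space. Fix $\chi\in C_c^\infty(\{|v|<1\})$ with $\sum_{x\in\mathbb Z^3}\chi(v-x)^2=1$. For a mesh $\eta\in(0,1]$ and $x\in\eta\mathbb Z^3$, let $\chi_x=\chi((\cdot-x)/\eta)$. We have
\[
\triangle_y(\chi_xu)=\chi_x(v+y)\triangle_yu+u\,\triangle_y\chi_x,\qquad\sum_x|\triangle_y\chi_x|^2\lesssim|y|^2,
\]
and for $|y|\le1$ only the points with $|x-v|\le2$ contribute. Hence, for $g\ge0$ and with constants depending on $\eta$ and $k$,
\begin{gather}
\|u\|_{X_k}^2\sim\sum_x\jb x^{2k}\|\chi_xu\|_{X_0}^2,\label{locX}\\
\cE_k(g;u)+\|g\|_{L^1_2}\|u\|_{L^2_{k+1}}^2\sim\sum_x\jb x^{2k}\cE_0(g;\chi_xu)+\|g\|_{L^1_2}\|u\|_{L^2_{k+1}}^2 .\label{locE}
\end{gather}

\subsection{Upper bounds}
We start with a single type of collision.

\begin{lem}\label{block}
Uniformly in $p$ and $v_*$,
\begin{gather}
\Big|\int\Phi_p\,\overline{(u'-u)}\,dv\Big|\lesssim\kappa_p^2\|u\|_{L^1},\label{cancel}\\
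\cE_{p,v_*}(u)\lesssim N_p(u)^2,\qquad|\cA_{p,v_*}(u,\psi)|\lesssim N_p(u)N_p(\psi).\label{bil}
\end{gather}
\end{lem}

\begin{proof}
We take $v_*=0$ and omit the indices. Thus $v=r\tau$ and $v'=S(r)\varsigma$, where $S(r)=r\cos(\Theta(r)/2)$. For fixed $r$, the law of $(\tau,\varsigma)$ is symmetric and has uniform marginals.

{\it Step 1: Cancellation.} By (A2), $|S/r-1|$ and $|\partial_rS-1|$ are at most $3\kappa^2/8$. So $S$ is a bi-Lipschitz bijection of $(0,\infty)$, and
\[
\int\Phi\,\overline{u'}\,dv=\int\tilde\Phi\,u\,dv,\qquad
\tilde\Phi(S(r))=\frac{r^2\Phi(r)}{S(r)^2\,\partial_rS(r)} .
\]
Since $|\Phi(r)-\Phi(S(r))|\lesssim\log(r/S(r))\lesssim\kappa^2$, we get $|\tilde\Phi-\Phi|\lesssim\kappa^2$. This proves \eqref{cancel}, which is a version of the cancellation lemma of \cite{ADVW}. It also shows that $\cE(u)\lesssim\|u\|_{L^2}^2$.

{\it Step 2: Functions in $H^1$.} Write $\tilde u=u(r\varsigma)$. We have
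\[
\int\Phi\,\overline{(\tilde u-u)^2}\,dv\lesssim\ell^2\|\nabla u\|_{L^2}^2,\qquad
\int\Phi\,\overline{(u'-\tilde u)^2}\,dv\lesssim\vartheta^2\ell^2\|\nabla u\|_{L^2}^2 .
\]
For the first bound, integrate $\nabla u$ along the arc from $r\tau$ to $r\varsigma$. Its length is at most $\ell$, and each intermediate point is uniform on the sphere. For the second, integrate along the radial segment. Its length is at most $\vartheta\ell$, and the maps $(1-t)r+tS(r)$ are uniformly bi-Lipschitz. In particular $\cE(u)\lesssim\ell^2\|\nabla u\|_{L^2}^2$. By \eqref{geo} and the symmetry of $(\tau,\varsigma)$,
\[
\cA(u,\psi)=-\frac12\int\Phi\,\overline{(\tilde u-u)(\tilde\psi-\psi)}\,dv+\int\Phi\,u\,\overline{(\psi'-\tilde\psi)}\,dv .
\]
Therefore
\begin{equation}\label{lowlow}
|\cA(u,\psi)|\lesssim\big(\ell\|\nabla u\|_{L^2}+\vartheta\|u\|_{L^2}\big)\,\ell\|\nabla\psi\|_{L^2}.
\end{equation}

{\it Step 3: Frequency splitting.} Write $u=u_<+u_>$ according to $|\xi|\le1/\ell$ or $|\xi|>1/\ell$. Then $\ell\|\nabla u_<\|_{L^2}+\|u_>\|_{L^2}\lesssim N(u)$, and the bound for $\cE$ follows from Steps 1 and 2. The Cauchy--Schwarz inequality now gives $|\cA(u,\psi)|\lesssim\|u\|_{L^2}N(\psi)$. The identity
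\[
u(\psi'-\psi)=\big((u\psi)'-u\psi\big)-(u'-u)\psi'
\]
and Step 1 give $|\cA(u,\psi)|\lesssim N(u)\|\psi\|_{L^2}$. We apply these two bounds to $\cA(u_>,\psi_<)$ and $\cA(u,\psi_>)$ respectively, and \eqref{lowlow} to $\cA(u_<,\psi_<)$.
\end{proof}

For measurable $J\subset\cI$ and mesh $\eta=1$, define
\[
[u]_J^2=\sum_x\jb x^{10}\int_JR_p^{-2}N_p(\chi_xu)^2d\mu .
\]
By \eqref{sumN} and \eqref{locX}, $[u]_J\lesssim\|u\|_{X_5}$.

\begin{prop}\label{upper}
For $g\ge0$ we have $\cE_k(g;u)\lesssim\|g\|_{L^1_2}\|u\|_{X_{k+1}}^2$. If $u\in X_5$ and $|\varphi|\le w$, then
\begin{equation}\label{tri}
\int_J|\cA_{p,v_*}(u^2,\varphi)|\,d\mu\lesssim\jb{v_*}^2\,[u]_J\big(\cN_{-3}(u^2,\varphi)+\|u\|_{X_{-1}}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $u_x=\chi_xu$. By the support condition in (A2), both $\cE_{p,v_*}(u_x)$ and $\cA_{p,v_*}(u_x^2,\varphi)$ vanish unless $R_p\lesssim\jb x\jb{v_*}$. In estimating them we may therefore insert the factor $R_p^{-2}\jb x^2\jb{v_*}^2$. The first assertion then follows from \eqref{locE}, \eqref{bil}, \eqref{sumN} and \eqref{locX}.

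For the second, set $\Psi=u_x\varphi$. Then
\[
u_x^2(\varphi'-\varphi)=u_x(\Psi'-\Psi)-\Psi(u_x'-u_x)-(u_x'-u_x)(\Psi'-\Psi)+\varphi'(u_x'-u_x)^2 .
\]
Lemma \ref{block} yields
\[
|\cA_{p,v_*}(u_x^2,\varphi)|\lesssim R_p^{-2}\jb x^2\jb{v_*}^2N_p(u_x)\big(N_p(u_x\varphi)+\jb x^2N_p(u_x)\big).
\]
We sum in $x$, integrate over $J$ and use the Cauchy--Schwarz inequality. The left side of \eqref{tri} is then bounded by $\jb{v_*}^2[u]_J(\|u\varphi\|_{X_{-3}}+\|u\|_{X_{-1}})$. Finally $\triangle_y(u\varphi)=u\triangle_y\varphi+\varphi(v+y)\triangle_yu$, so that $\|u\varphi\|_{X_{-3}}\lesssim\cN_{-3}(u^2,\varphi)+\|u\|_{X_{-1}}$.
\end{proof}

\subsection{The lower bound}
Coercivity estimates are proved in \cite{ADVW} and \cite{He} for kernels bounded below by a product. Here the singular measure depends on $r$. We first control rotations about each collision partner and then compose them to obtain translations.

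\begin{prop}\label{lower}
Let $g$ be a probability density with $\int g(w+\log_+g)\le E$. Then
\[
\|u\|_{X_{k-2}}^2\le C(E,k)\big(\cE_k(g;u)+\|u\|_{L^2_{k+1}}^2\big).
\]
\end{prop}

\begin{proof}
{\it Step 1: Three centers.} Choose $L$ such that $g$ has mass at least $3/4$ in $\{|v|\le L\}$. By the entropy bound there is $\eta\in(0,1]$ with the following property. Inside $\{|v|\le L\}$, the union of any ball of radius $2\eta$ and the $\eta$-neighborhood of any line has mass at most $1/4$.

Fix $x\in\R^3$. Call a triple $(v_0,v_1,v_2)$ admissible if $|v_i|\le L$, $|v_i-x|\ge2\eta$, $|v_1-v_0|\ge\eta$, and $v_2$ is at distance at least $\eta$ from the line through $v_0$ and $v_1$. Choosing the points one after another, we see that admissible triples have $g^{\otimes3}$-measure at least $1/8$. In Steps 2 and 3 we fix such a triple and assume that $u$ is supported in $\{|v-x|\le\eta\}$.

{\it Step 2: Spherical harmonics.} Let $a,b\in L^2(\Sp)$ have components $a_l,b_l$ of degree $l$, and let $\varsigma$ make the angle $\phi\le\pi/2$ with $\tau$. The Funk--Hecke formula gives
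\begin{align*}
\int_{\Sp}\overline{(b(\varsigma)-a(\tau))^2}\,d\tau
&=\sum_l\big(\|a_l\|^2+\|b_l\|^2-2P_l(\cos\phi)\jb{a_l,b_l}\big)\\
&\ge\sum_l\big(1-P_l(\cos\phi)^2\big)\|a_l\|^2 .
\end{align*}
By Lemma \ref{legendre}, this is $\gtrsim\sum_l\min(1,l^2\phi^2)\|a_l\|^2$. We apply the inequality on each sphere centered at $v_i$, with $\phi=\theta/2$. The spheres that meet the support of $u$ have $\eta\le r\lesssim\jb x$. Let $u^i_l$ be the component of $u$ of degree $l$ about $v_i$. Then (A3) gives
\begin{equation}\label{sph}
\sum_lW(l)\|u^i_l\|_{L^2}^2\lesssim\jb x^4\Big(\|u\|_{L^2}^2+\int_\cI\cE_{p,v_i}(u)\,d\mu\Big).
\end{equation}

{\it Step 3: From rotations to translations.} Let $z_i=v_i-v_0$ and $|y|\le\ell\le1$. Write $y=y_1+y_2$ with $y_i\perp z_i$ and $|y_i|\lesssim\ell$. After dividing $y_i$ into a bounded number of equal parts, we may assume $|y_i|\le|z_i|$. Then
\[
y_i=(\mathcal R-\mathcal R^{-1})z_i=(I-\mathcal R^{-1})z_i-(I-\mathcal R)z_i
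\]
for a rotation $\mathcal R$ of angle $O(\ell)$ with axis orthogonal to $y_i$ and $z_i$. Translation by $(I-\mathcal R)z_i$ is the rotation $\mathcal R^{-1}$ about $v_0$ followed by the rotation $\mathcal R$ about $v_i$. Thus translation by $y$ is a product of boundedly many rotations of angle $O(\ell)$ about the three centers.

On harmonics of degree $l$, a rotation of angle $\phi$ has eigenvalues $e^{\mathrm ij\phi}$ with $|j|\le l$. The triangle inequality therefore gives
\[
\|\triangle_yu\|_{L^2}^2\lesssim\sum_{i=0}^2\sum_l\min(1,\ell^2l^2)\|u^i_l\|_{L^2}^2 .
\]
By the definitions of $\nu$ and $W$, it follows that $\|u\|_{X_0}^2\lesssim\sum_{i,l}W(l)\|u^i_l\|_{L^2}^2$. We use \eqref{sph} and average over admissible triples to get
\[
\|u\|_{X_0}^2\lesssim\jb x^4\big(\|u\|_{L^2}^2+\cE_0(g;u)\big).
\]
For general $u$, apply this to $\chi_xu$ with mesh $\eta$, multiply by $\jb x^{2k-4}$, and sum using \eqref{locX} and \eqref{locE}.
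\end{proof}

\section{Chain rule and weighted entropy estimates for H-solutions}\label{S3}

\subsection{Local regularity and the chain rule}
The first lemma follows the computation of \cite{ADVW}.

\begin{lem}\label{local}
Every H-solution satisfies $\int_0^T\|\sqrt f\|_{X_{-2}}^2dt<\infty$.
\end{lem}

\begin{proof}
Let $F=ff_*$. The negative part of $F\log(f/f')$ is at most $f_*f'$, which is $\mathbf B^1_n$-integrable by \eqref{cancel}. The symmetries of $\mathbf B^1_n$ then give
\[
D(f)\ge\frac12\int F\log\frac F{F'}\dB^1_n=\int f_*\hh(f,f')\dB^1_n-\int f_*(f'-f)\dB^1_n .
\]
The last integral is bounded uniformly in $n$, again by \eqref{cancel}. Hence $\cE_0(f;\sqrt f)\le D(f)+C$, and Proposition \ref{lower} applies.
\end{proof}

For $z\in[0,\infty)^2$ we write $\sqrt z=(\sqrt{z_1},\sqrt{z_2})$.

\begin{lem}\label{chain}
Let $\beta$ be Lipschitz on $[0,\infty)^2$ and $C^1$ away from the origin. At the origin, give $\nabla\beta$ any value. Assume that
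\begin{equation}\label{adm}
|\sqrt z|\,|\nabla\beta(z)-\nabla\beta(\tilde z)|\le C|\sqrt z-\sqrt{\tilde z}| .
\end{equation}
Then for H-solutions $f,g$, for $\omega\in C_c^2$ and for $0\le t_0\le t_1\le T$,
\[
\Big[\int\omega\beta(f,g)\,dv\Big]_{t_0}^{t_1}
=\int_{t_0}^{t_1}\Big(\jb{Q(f,f),\omega\partial_1\beta(f,g)}+\jb{Q(g,g),\omega\partial_2\beta(f,g)}\Big)dt .
\]
\end{lem}

\begin{proof}
Let $j_\epsilon$ be an even, nonnegative, compactly supported mollifier, and let $f^\epsilon=j_\epsilon*f$ and $g^\epsilon=j_\epsilon*g$. These functions are Lipschitz in time. So the formula holds with $\beta(f^\epsilon,g^\epsilon)$ on the left, and with the test function
\[
\varphi^\epsilon=j_\epsilon*\big(\omega\,\partial_1\beta(f^\epsilon,g^\epsilon)\big)
\]
and its analogue on the right. The left side converges because $\beta$ is Lipschitz. By symmetry it suffices to treat the first term on the right. Put $\varphi^0=\omega\partial_1\beta(f,g)$. The functions $\varphi^\epsilon$ are uniformly bounded and have a common compact support.

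{\it Step 1: The kernel $B^0+B^1_n$.} Fix $t$ with $D(f_t)<\infty$, and let $G=\{f_t>0\}$. Almost everywhere on $G$ we have $\partial_1\beta(f^\epsilon,g^\epsilon)\to\partial_1\beta(f,g)$ and $j_\epsilon*1_{G^c}\to0$. Hence $\varphi^\epsilon\to\varphi^0$ in $L^1(G)$. The measure $ff_*(\mathbf B^0+\mathbf B^1_n)$ is finite, and its images under $v$ and $v'$ are absolutely continuous. Both images are carried by $G$, since $D(f_t)<\infty$. So the contribution of this kernel converges for almost every $t$, and then in $L^1(0,T)$ by dominated convergence.

{\it Step 2: The remaining collisions.} We use Jensen's inequality, then \eqref{adm}, and then the bound $(\triangle_y\sqrt{f^\epsilon})^2\le j_\epsilon*(\triangle_y\sqrt f)^2$. This gives
\[
\cN_0(f,\varphi^\epsilon)\le\cN_0\big(f^\epsilon,\omega\partial_1\beta(f^\epsilon,g^\epsilon)\big)
\lesssim\|\sqrt f\|_{X_{-2}}+\|\sqrt g\|_{X_{-2}},
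\]
uniformly in $0\le\epsilon\le1$. Take $\zeta\in C_c^\infty$ equal to one within distance one of the supports. Then $\cA_{p,v_*}(f,\varphi^\epsilon)=\cA_{p,v_*}(\zeta^2f,\varphi^\epsilon)$. By \eqref{tri} and Lemma \ref{local}, the contribution of $\cI\setminus\cI_n$ is at most
\[
C\Big(\int_0^T[\zeta\sqrt f]_{\cI\setminus\cI_n}^2dt\Big)^{1/2}.
\]
This bound is independent of $\epsilon$ and tends to zero as $n\to\infty$.
\end{proof}

\subsection{Propagation of the weighted entropy}
For a weight $\omega$ we write $\omega_L=\omega\,\zeta(\cdot/L)$, where $\zeta\in C_c^\infty$ takes values in $[0,1]$ and equals one near zero.

\begin{prop}\label{apriori}
Every H-solution with $\cM(f_0)<\infty$ satisfies
\[
\sup_{t\le T}\int f(w^9+w^7\log_+f)\,dv+\int_0^T\|\sqrt f\|_{X_5}^2dt\le C,
\]
where $C$ depends only on $B$, $T$ and an upper bound for $\cM(f_0)$.
\end{prop}

\begin{proof}
We write $F=ff_*$. Note that $B^0(r,[0,\pi])\lesssim w+w_*$ and $w'+w_*'=w+w_*$.

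{\it Step 1: Moments.} This is a Povzner argument. Let $\phi$ be smooth and convex, equal to $x^9$ on $[0,1]$ and affine on $[2,\infty)$. Put $\phi^L(x)=L^9\phi(x/L)$. The function $\phi^L(w)$ is the sum of a collision invariant and an element of $C_c^2$. It is an admissible test function because mass and energy are conserved. If $w_*\le w$, superadditivity gives
\[
\{\phi^L(w)\}\le\phi^L(w+w_*)-\phi^L(w)\lesssim\frac{w_*}w\phi^L(w),
\]
and the other case is symmetric. We use this for $Q^0$, and \eqref{taylor} for $Q^1$, to get
\begin{equation}\label{povzner}
\jb{Q(f,f),\phi^L(w)}\lesssim\int fw\int f\phi^L(w).
\end{equation}
Gronwall's lemma and the limit $L\to\infty$ bound $\int fw^9$. Since $f\log_-f\le fw+e^{-w}$, we also get $\int w^8f\log_-f\le C$.

{\it Step 2: Truncated entropy.} Let $K>1$ and $\omega=w^7$. Let $\Lambda(x)$ be $\log x$ truncated to $[-\log K,\log K]$, and set
\[
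\beta(x)=\int_0^x\Lambda(s)\,ds,\qquad\Pi(x)=x\Lambda(x)-\beta(x)\in[0,x].
\]
We have $\sqrt x\,|\Lambda(x)-\Lambda(y)|\le C_K|\sqrt x-\sqrt y|$, as one checks separately for $y\le x/4$ and $y>x/4$. So Lemma \ref{chain} applies to $\beta((z_1+z_2)/2)$, with $g=f$ and the weight $\omega_L$. From now on $\Lambda,\beta,\Pi$ are evaluated at $f$. Put $Z=\int\omega f\Lambda_+$. By Step 1, $Z$ is bounded for fixed $K$, and
\[
Z-C\le\int\omega\beta\le Z,\qquad\int\omega|\beta|\le Z+C .
\]

{\it Step 3: The part $Q^1$.} We have the identity
\[
f\big((\omega_L\Lambda)'-\omega_L\Lambda\big)
=\big((\omega_L\Pi)'-\omega_L\Pi\big)+\beta\,(\omega_L'-\omega_L)-\omega_L'd_K,
\]
where
\[
d_K=\int_{f'}^f\frac{f-s}s1_{[1/K,K]}(s)\,ds\ge0 .
\]
By \eqref{cancel} and \eqref{taylor},
\[
\jb{Q^1(f,f),\omega_L\Lambda}\le C(1+Z)-\int f_*\omega_L'd_K\dB^1 .
\]
We let $L\to\infty$, using Fatou's lemma for the last integral and dominated convergence for the other terms in the chain rule.

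{\it Step 4: The part $Q^0$.} No cancellation lemma is available for $B^0$, so we treat the two outgoing particles together. Set
\[
\Omega=(w+w_*)^7,\qquad G=\max(1,f)\max(1,f_*).
\]
Then $\omega'+\omega_*'\le\Omega$. Both $\Lambda'$ and $\Lambda_*'$ are at most
\[
\min(\log K,\log G')\le\Lambda_++(\Lambda_*)_++\log_+(G'/G).
\]
Hence
\[
\jb{Q^0(f,f),\omega\Lambda}=\frac12\int F\{\omega\Lambda\}\dB^0
\le\int F\Big((\Omega-\omega)\Lambda_++\omega\Lambda_-+\Omega\log_+\frac{G'}G\Big)\dB^0 .
\]
Since $(w+w_*)(\Omega-\omega)\lesssim w^7w_*^8$, the first term is at most $CZ$. The second is bounded by Step 1. For the third, $F\le G$ implies
\[
F\log_+(G'/G)\le F(w+w_*)+e^{-w-w_*}G' .
\]
The first summand is controlled by $\int fw^9$. In the second we may replace $G'$ by $G\le(1+f)(1+f_*)$, by the symmetry of $\mathbf B^0$. Thus $\jb{Q^0(f,f),\omega\Lambda}\le C(1+Z)$.

{\it Step 5: Conclusion.} Gronwall's lemma bounds $\sup_tZ+\int_0^T\!\int f_*\omega'd_K\dB^1dt$ independently of $K$. As $K\to\infty$, $d_K$ increases to $\hh(f,f')$. This gives the entropy bound and $\int_0^T\cE_7(f;\sqrt f)\,dt\le C$. Proposition \ref{lower} with $k=7$ completes the proof.
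\end{proof}

\section{Lipschitz stability in the weighted $L^1$ norm}\label{S4}

\subsection{Proof of \eqref{stab}}
Let $f,g$ be H-solutions with $\cM(f_0)+\cM(g_0)<\infty$. Set
\[
h=f-g,\qquad m=f+g,\qquad Y(t)=\|h\|_{L^1_2},\qquad a(t)=\|\sqrt f\|_{X_5}+\|\sqrt g\|_{X_5}.
\]
Then $a\ge1$ and $\|\sqrt m\|_{X_5}\le a$. Proposition \ref{apriori} gives $\int_0^Ta^2dt\le C$. For a constant $\delta\in(0,1]$, define
\[
\beta(f,g)=\max_{|s|\le1}\Big(hs-\frac\delta2ms^2\Big).
\]
The maximizer $\psi$ is $h/(\delta m)$ truncated to $[-1,1]$. We set $\psi=0$ where $m=0$. Then
\begin{gather}
\max\Big(0,|h|-\frac\delta2m\Big)\le\beta\le h\psi\le|h|,\label{hub1}\\
hs-\frac\delta2ms^2\le\beta-\frac\delta2m(s-\psi)^2\qquad(|s|\le1),\label{hub2}
\end{gather}
and
\[
\partial_1\beta=\psi-\frac\delta2\psi^2,\qquad\partial_2\beta=-\psi-\frac\delta2\psi^2 .
\]
As a function of $z=(f,g)$, $\psi$ is a Lipschitz function of the unit vector $\sqrt z/|\sqrt z|$. So \eqref{adm} holds, and $b:=\cN_{-1}(m,\psi)\lesssim a/\delta$. We apply Lemma \ref{chain} with the weight $w_L$. The constants below do not depend on $\delta$ or $L$.

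{\it Step 1: The dissipative terms.} We split
\[
2Q^1(f,f)=Q^1(m,f)+Q^1(h,f),\qquad2Q^1(g,g)=Q^1(m,g)-Q^1(h,g).
\]
Each resulting pairing converges absolutely by \eqref{tri}. By \eqref{hub2}, the two terms with first argument $m$ contribute
\begin{align*}
&\frac12\int m_*\Big(w_L'\big(h\psi'-\tfrac\delta2m\psi'^2\big)-w_L\beta\Big)\dB^1\\
&\qquad\le\frac12\int m_*\beta\,(w_L'-w_L)\dB^1-\frac\delta4\int m_*m\,w_L'(\psi'-\psi)^2\dB^1 .
\end{align*}
The first integral on the right is at most $CY$, by \eqref{taylor} and \eqref{hub1}.

{\it Step 2: The terms with first argument $h$.} The test functions $\varphi=w_L\partial_i\beta$ satisfy
\[
|\varphi|\le2w,\qquad|\triangle_y\varphi|\lesssim\jb v^2|\triangle_y\psi|+\jb v|y|\quad(|y|\le1).
\]
Thus $\cN_{-3}(m,\varphi)\lesssim b+1$. By \eqref{tri} with $J=\cI$, these terms are bounded by $CYa(b+a)$.

{\it Step 3: The part $Q^0$.} As $L\to\infty$, its contribution converges to
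\[
\frac12\int hm_*\{w\psi\}\dB^0-\frac\delta4\int(ff_*+gg_*)\{w\psi^2\}\dB^0 .
\]
As in the cutoff theory, conservation of energy cancels the highest weight. Indeed, by \eqref{hub1},
\[
h\{w\psi\}\le|h|(w+2w_*)-wh\psi\le2|h|w_*+\delta mw .
\]
Since $B^0(r,[0,\pi])\lesssim ww_*$ and $\int mw^2\le C$, the contribution is at most $C(Y+\delta)$.

{\it Step 4: Absorption.} Let $\cD=\int m_*m\,w'(\psi'-\psi)^2\dB^1$. Steps 1--3 and Fatou's lemma give
\begin{equation}\label{pre}
\Big[\int w\beta\Big]_{t_0}^t+\frac\delta4\int_{t_0}^t\cD\,ds\le C\int_{t_0}^t\big(Y+\delta+Ya(b+a)\big)\,ds .
\end{equation}
For $u=\sqrt m\,\psi$ we have $u'-u=\sqrt m(\psi'-\psi)+\psi'(\sqrt{m'}-\sqrt m)$, and the same identity holds for $\triangle_yu$. We apply Proposition \ref{lower} to the density $m/2$ with $k=1$, and then Proposition \ref{upper}. This yields
\[
b^2\lesssim\|u\|_{X_{-1}}^2+a^2\lesssim\cE_1(m;u)+a^2\lesssim\cD+\cE_1(m;\sqrt m)+a^2\lesssim\cD+a^2 .
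\]
Young's inequality in \eqref{pre} now gives
\begin{equation}\label{key}
\Big[\int w\beta\Big]_{t_0}^t\le C\int_{t_0}^ta^2\Big(Y+\delta+\frac{Y^2}\delta\Big)ds .
\end{equation}

{\it Step 5: Choice of the threshold.} Fix $[t_0,t_1]\subset[0,T]$, and let $Y^*=\sup_{[t_0,t_1]}Y$. We may assume $Y^*>0$. The number $E=\int wm$ is constant in time and $Y^*\le E$. Choose $\delta=Y^*/E$. By \eqref{hub1} and \eqref{key},
\[
Y^*\le Y(t_0)+\frac12Y^*+C_1Y^*\int_{t_0}^{t_1}a^2dt .
\]
Hence $Y^*\le4Y(t_0)$ whenever $C_1\int_{t_0}^{t_1}a^2dt\le1/4$. The interval $[0,T]$ can be divided into at most $1+4C_1\int_0^Ta^2dt$ intervals with this property. This proves \eqref{stab}, and with it uniqueness.\qed

\section{Existence and propagation of chaos via Kac's process}\label{S5}

We show that every limit point of the empirical measure is an H-solution. This compactness scheme goes back to Sznitman \cite{Sz}. Passing entropy and dissipation bounds to the limit in order to reach a uniqueness class is an idea used in \cite{FHM} and, for cutoff Kac processes, in \cite{Er}.

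\subsection{Proof of Theorem \ref{T2} and end of the proof of Theorem \ref{T1}}
Let $M$ be the standard Gaussian density. Write $H(\cdot|\cdot)$ for relative entropy and $H_0=H(f_0|M)<\infty$. The process has bounded jump rates and is reversible with respect to $M^{\otimes N}$. Its density $F^N_t$ therefore satisfies the usual entropy inequality
\begin{equation}\label{HN}
\frac1NH(F^N_t|M^{\otimes N})+\int_0^tD^N(s)\,ds\le H_0,
\end{equation}
where
\[
D^N=\frac1{2N^2}\sum_{i\ne j}\iint\overline{\hh\big(F^N(V),F^N(V^{ij})\big)}\,B_n(|v_i-v_j|,d\theta)\,dV
\]
and $V^{ij}$ is the configuration after the collision of $i$ and $j$.

{\it Step 1: Compactness.} Put $M_2=\int w\,d\pi^N_t$ and $M_4=\int w^2d\pi^N_t$. The first quantity is conserved. The computation leading to \eqref{povzner}, applied to $w^2$, bounds the drift of $M_4$ by $CM_2M_4$, uniformly in $n$. So $e^{-CM_2t}M_4(t)$ is a nonnegative supermartingale. It follows that $\sup_{t\le T}M_4$ is bounded in probability.

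Let $Q_n$ be the operator with kernel $B_n$. For $\varphi\in C_c^2$,
\begin{equation}\label{mart}
\int\varphi\,d\pi^N_t-\int\varphi\,d\pi^N_0-\int_0^t\jb{Q_n(\pi^N,\pi^N),\varphi}\,ds
\end{equation}
is a martingale. Since $\int\overline{\{\varphi\}^2}B(r,d\theta)\lesssim w+w_*$, its supremum on $[0,T]$ has second moment $O(1/N)$. The integrand in \eqref{mart} is $O(M_2)$. Therefore $(\pi^N)$ is tight, and its limit points have continuous paths.

Passing to a subsequence and using Skorokhod's representation, we may assume that $\pi^N_t\to f_t$ almost surely, uniformly in $t$. Here $f$ is a random continuous path of probability measures. It starts from $f_0$, and its fourth moment is almost surely bounded on $[0,T]$.

{\it Step 2: Entropy of the limit.} The law of the process has relative entropy $NH_0$ with respect to the stationary process. Take times $t_1,\dots,t_K$ and bounded continuous functions $\varphi_k$ with $\int e^{\varphi_k}M\le1$. Under the stationary law, $\exp(N\max_k\int\varphi_kd\pi^N_{t_k})$ has expectation at most $K$. The variational formula for the entropy gives
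\[
\EE\max_{k\le K}\int\varphi_k\,d\pi^N_{t_k}\le H_0+\frac{\log K}N .
\]
Let $N\to\infty$, and then exhaust a countable dense family of times and functions. By lower semicontinuity in $t$,
\[
\EE\sup_{t\le T}H(f_t|M)\le H_0 .
\]
In particular, almost surely every $f_t$ is a density.

{\it Step 3: The equation.} We claim that, for fixed $t$ and every Borel function $A$ with $|A(v,v_*)|\lesssim w+w_*$,
\begin{equation}\label{borel}
\iint A\,d\pi^N_td\pi^N_t\longrightarrow\iint A\,f_t(v)f_t(v_*)\,dv\,dv_*\qquad\text{in probability.}
\end{equation}
The fourth moments reduce this to bounded $A$ with compact support. Approximate such an $A$ in $L^1(\R^6)$ by uniformly bounded continuous functions with a common compact support. On the right, the error tends to zero because $f_t$ is a density. On the left, the diagonal contributes $O(1/N)$. By \eqref{HN} and superadditivity of entropy, the two-particle marginals have relative entropy at most $3H_0$. They are thus uniformly integrable, and the expected error off the diagonal is small uniformly in $N$. This proves \eqref{borel}.

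Replacing $Q_n$ by $Q$ in \eqref{mart} changes the integrand by at most
\[
CM_4\Big(n^{-2}+\int_{\cI\setminus\cI_n}\vartheta_p^2\,d\mu\Big),
\]
which tends to zero in probability. We apply \eqref{borel} to $A=\int\overline{(\varphi'-\varphi)}B(r,d\theta)$. The bound $O(M_2)$ lets us integrate in time. Using countably many $\varphi$ and $t$, and then continuity, we find that $f$ almost surely satisfies the weak formulation. Applying \eqref{borel} to $A=w$ shows that it conserves energy.

{\it Step 4: Dissipation of the limit.} Fix $t$ and $n_0$. For a function $\Xi\in C_c(\R^{12})$ of $(v,v_*,v',v_*')$, let $\check\Xi$ be obtained by exchanging the two pairs. Set
\[
J_\Xi(\pi)=\iiint\overline{(\Xi+1-e^{\check\Xi})}\,B_{n_0}(r,d\theta)\,d\pi(v)\,d\pi(v_*).
\]
Recall that $\hh(x,y)=\sup_s\big(xs+y(1-e^s)\big)$. The corresponding variational formula for measures provides a sequence $\Xi_1=0,\Xi_2,\dots$ such that, with $J_k=J_{\Xi_k}$,
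\[
\sup_kJ_k(g)=\int\hh(gg_*,g'g_*')\dB_{n_0}\qquad\text{for every probability density }g .
\]
Fix $K$, and define weights on configurations by
\[
\alpha_k(V)=\frac{e^{\sqrt NJ_k(\pi^N)}}{\sum_{l\le K}e^{\sqrt NJ_l(\pi^N)}},\qquad k\le K .
\]
One collision changes $J_k(\pi^N)$ by $O(1/N)$, and hence $\alpha_k$ by $O(N^{-1/2})$. For $n\ge n_0$ we bound $D^N$ from below by replacing $B_n$ with $B_{n_0}$ and using
\[
\hh\big(F^N(V),F^N(V^{ij})\big)\ge\sum_{k\le K}\alpha_k(V)\big(F^N(V)\Xi_k+F^N(V^{ij})(1-e^{\Xi_k})\big).
\]
Exchanging $V$ and $V^{ij}$ in the second term, we obtain
\[
2D^N(t)\ge\EE\sum_{k\le K}\alpha_kJ_k(\pi^N_t)-O(N^{-1/2})\ge\EE\max_{k\le K}J_k(\pi^N_t)-O(N^{-1/2}).
\]
Let $N\to\infty$ using \eqref{borel}. Then let $K\to\infty$ and $n_0\to\infty$ by monotone convergence. This gives $\EE D(f_t)\le\liminf D^N(t)$. By Fatou's lemma and \eqref{HN}, $\EE\int_0^TD(f_t)\,dt\le H_0$.

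{\it Step 5: Conclusion.} Almost surely, $f$ is an H-solution with datum $f_0$. This proves existence and completes Theorem \ref{T1}. By uniqueness, all limit points equal the same deterministic path. Theorem \ref{T2} follows.\qed

\section{Toolbox: Legendre polynomials and classical scattering}\label{S6}

\subsection{Legendre polynomials}
\begin{lem}\label{legendre}
For $l\ge0$ and $0\le\phi\le\pi/2$, we have $1-P_l(\cos\phi)^2\gtrsim\min(1,l^2\phi^2)$.
\end{lem}

\begin{proof}
We use two classical facts \cite[\S4.9 and Theorem 7.3.3]{Sze}. The first is that $P_l(\cos\phi)=\sum_{|j|\le l}c_j\cos j\phi$ with $c_j\ge0$. Expansion at $\phi=0$ gives $\sum c_j=1$ and $\sum c_jj^2=l(l+1)/2$. So $0\le P_l(\cos\phi)\le1-l^2\phi^2/\pi^2$ when $l\phi\le\pi/2$. The second is Bernstein's inequality $P_l(\cos\phi)^2\le2/(\pi l\sin\phi)$. Its right side is at most $2/\pi$ when $l\phi\ge\pi/2$.
\end{proof}

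\subsection{Proof of Theorem \ref{T3}}
Let $R_j=2^{j+1}$ for $j\ge0$. Take a smooth partition of unity $(\zeta_j)$ on $(0,\infty)$ with $r|\partial_r\zeta_j|\lesssim1$, where $\zeta_0$ is supported in $(0,2]$ and $\zeta_j$ in $[R_j/4,R_j]$ for $j\ge1$.

\smallskip
{\it Case 1: Potentials.}

{\it Step 1: The deflection formula.} For particles of unit mass, put $V=4U/r^2$. We introduce $z=b\sqrt r$, so that $2\pi r\,b\,db=2\pi z\,dz$. By \eqref{U},
\[
|V|+\rho|\dot V|+\rho^2|\ddot V|\lesssim z^{-4}\qquad\text{for }\rho\ge b/2\ge\rho_0 .
\]
Assume that $b,z\ge z_0$, where $z_0$ is large. Firsov's variable $y=\rho\sqrt{1-V(\rho)}$ is then increasing on $[b/2,\infty)$, and $y(b/2)<b$. The trajectory turns at $y=b$ and does not reach the core. Its signed deflection is
\[
\pi-2b\int_{y>b}\frac{d\rho}{\rho\sqrt{y^2-b^2}} .
\]
Since $\pi=2b\int_b^\infty y^{-1}(y^2-b^2)^{-1/2}dy$, we obtain
\begin{equation}\label{defl}
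\theta(r,b)=2\int_1^\infty|J|_{y=bt}\,\frac{dt}{t\sqrt{t^2-1}},\qquad
J=1-\frac{d\log\rho}{d\log y}=\frac{-\rho\dot V}{2(1-V)-\rho\dot V}.
\end{equation}
Here we used that $J$ has constant sign. At fixed $z$ and $t$, the derivative of $\log\rho$ with respect to $\log r$ is bounded. The function $J$ and its first derivatives in $\log\rho$ and $\log r$ are $O(z^{-4})$. Therefore
\begin{equation}\label{lip}
\theta(r,z/\sqrt r)+r\Big|\frac d{dr}\theta(r,z/\sqrt r)\Big|\lesssim z^{-4}.
\end{equation}

{\it Step 2: Size of the deflection.} By the last condition in \eqref{U}, the function $\lambda=|U/\dot U|$ is Lipschitz and $|\ddot U/\dot U|\lesssim1/\lambda$. Moreover
\[
|y-\rho|\le\rho|V|=\lambda(\rho)\,\rho|\dot V|\lesssim z_0^{-4}\lambda(\rho).
\]
It follows that $|\dot U(\rho)|\sim|\dot U(y)|$. Then \eqref{defl} gives
\begin{equation}\label{size}
\theta(r,b)\sim\frac{\alpha(b)}{r^2},\qquad\alpha(b)=\int_1^\infty\frac{b|\dot U(bt)|}{\sqrt{t^2-1}}\,dt .
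\end{equation}
By the first condition in \eqref{U}, $b^4\alpha(b)$ is bounded, and $b^4\alpha(b)\lesssim b_1^4\alpha(b_1)$ for $b\ge b_1\ge\rho_0$.

{\it Step 3: The decomposition.} Let $\cI$ be the set of pairs $p=(j,z)$ with $z\ge z_0\sqrt{R_j}$, with the measure $2\pi z\,dz$ for each $j$. Set $R_p=R_j$ and $\Phi_p=\zeta_j$. Define $\Theta_p(r)=\theta(r,z/\sqrt r)$ for $r\le R_j$, and extend it by a constant. By \eqref{lip} and \eqref{size} we may take
\[
\vartheta_p=CR_j^{-2}\alpha\big(z/\sqrt{R_j}\big)\le\kappa_p=C'z^{-4}.
\]
For large $z_0$ we have $R_p\kappa_p\le1$. Also $\int\kappa_p^2d\mu\lesssim\sum_jR_j^{-3}<\infty$. This is (A2). The remaining collisions have total rate $\sum_j\zeta_j(r)\pi z_0^2R_j\lesssim1+r$, whatever their angles are. This is (A1).

To check (A3), substitute $z=b\sqrt{R_j}$ in the definition of $W$:
\[
W(\xi)\lesssim1+\sum_jR_j^{-1}\int_{z_0}^\infty\min(1,\alpha(b)^2\xi^2)\,b\,db .
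\]
If $r\ge r_0$, all collisions with $b\ge b_1:=2z_0\max(1,r_0^{-1/2})$ belong to $B^1$. Hence, by \eqref{size},
\[
\int\min(1,\theta^2\xi^2)B^1(r,d\theta)\gtrsim r_0(1+r)^{-4}\int_{b_1}^\infty\min(1,\alpha(b)^2\xi^2)\,b\,db .
\]
The integral over $[z_0,b_1]$ is at most $b_1^2$, so (A3) follows.

\smallskip
{\it Case 2: Product kernels.} Let $\cI$ be the set of pairs $p=(j,\theta)$ with $0<\theta\le1/R_j$, with the measure $R_j^\gamma\mathsf b(\theta)d\theta$ for each $j$. Take
\[
R_p=R_j,\qquad\Phi_p=(r/R_j)^\gamma\zeta_j(r),\qquad\Theta_p=\vartheta_p=\kappa_p=\theta .
\]
Then $\int\kappa_p^2d\mu\lesssim\sum_jR_j^{\gamma+2s-2}<\infty$, and the remaining rate is $O((1+r)^{\gamma+2s})$. This gives (A1) and (A2). Moreover
\[
W(\xi)\lesssim1+\sum_jR_j^{\gamma-2}(R_j\xi)^{2s}\lesssim1+\xi^{2s}.
\]
Let $r\ge r_0$. If $\xi\ge C(1+r)$ with $C$ large, all angles $\theta\le1/\xi$ belong to $B^1$, and they contribute at least $c\,r_0^\gamma\xi^{2s}$ to the left side of (A3). Otherwise $W(\xi)\lesssim(1+r)^2$. In both cases (A3) holds.\qed

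\section{Conclusions and perspectives}
We have shown that a weighted entropy bound on the data suffices for uniqueness, Lipschitz stability in $L^1_2$ and propagation of chaos for the homogeneous Boltzmann equation. The only information needed about the potential concerns its tail.

Our results leave three questions open.
\begin{enumerate}
\item Potentials decaying more slowly than $\rho^{-4}$ are excluded, because $\int\kappa_p^2d\mu$ diverges at small relative speeds. Does \eqref{stab} extend to moderately soft potentials?
\item Can the weight in $\cM(f_0)$ be removed, so that only finite mass, energy and entropy are assumed?
\item Theorem \ref{T2} gives no rate. Can the functional of Section \ref{S4} be used directly on the particle system to obtain one?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, Arch. Ration. Mech. Anal. 152 (2000).
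\bibitem{A} L. Arkeryd, On the Boltzmann equation I, II, Arch. Ration. Mech. Anal. 45 (1972).
\bibitem{DM} L. Desvillettes and C. Mouhot, Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range interactions, Arch. Ration. Mech. Anal. 193 (2009).
\bibitem{DGJ} T. Dong, S. Guo and J. Ji, Uniqueness for the spatially homogeneous Boltzmann equation in critical Sobolev spaces, arXiv:2608.22579.
\bibitem{Du} K. Du, Cumulative collisions and quantitative chaos in Kac's program, arXiv:2612.36337.
\bibitem{Er} M. Erbar, A gradient flow approach to the Boltzmann equation, J. Eur. Math. Soc. 26 (2024).
\bibitem{FW} K. W. Ford and J. A. Wheeler, Semiclassical description of scattering, Ann. Physics 7 (1959).
\bibitem{FG} N. Fournier and H. Gu\'erin, On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular singularity, J. Stat. Phys. 131 (2008).
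\bibitem{FHM} N. Fournier, M. Hauray and S. Mischler, Propagation of chaos for the 2D viscous vortex model, J. Eur. Math. Soc. 16 (2014).
\bibitem{FMi} N. Fournier and S. Mischler, Propagation of chaos for the homogeneous Boltzmann equation with moderately soft potentials, arXiv:2512.24065.
\bibitem{FM} N. Fournier and C. Mouhot, On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate angular singularity, Comm. Math. Phys. 289 (2009).
\bibitem{He12} L.-B. He, Well-posedness of spatially homogeneous Boltzmann equation with full-range interaction, Comm. Math. Phys. 312 (2012).
\bibitem{He} L.-B. He, Sharp bounds for Boltzmann and Landau collision operators, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{Hey} D. Heydecker, Kac's process with hard potentials and a moderate angular singularity, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{K} M. Kac, Foundations of kinetic theory, Proc. Third Berkeley Symp. Math. Statist. Probab., vol. III, 1956.
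\bibitem{MM} S. Mischler and C. Mouhot, Kac's program in kinetic theory, Invent. Math. 193 (2013).
\bibitem{MW} S. Mischler and B. Wennberg, On the spatially homogeneous Boltzmann equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).
\bibitem{Sze} G. Szeg\H o, Orthogonal Polynomials, 4th ed., Amer. Math. Soc., 1975.
\bibitem{Sz} A.-S. Sznitman, \'Equations de type de Boltzmann, spatialement homog\`enes, Z. Wahrsch. Verw. Gebiete 66 (1984).
\bibitem{Tab} C. Tabary, Propagation of chaos for the Boltzmann equation with very soft potentials, arXiv:2604.13855.
\bibitem{Ta} H. Tanaka, Probabilistic treatment of the Boltzmann equation of Maxwellian molecules, Z. Wahrsch. Verw. Gebiete 46 (1978).
\bibitem{TV} G. Toscani and C. Villani, Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas, J. Stat. Phys. 94 (1999).
\bibitem{V} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, Arch. Ration. Mech. Anal. 143 (1998).
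\end{thebibliography}
\end{document}
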